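\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Theo}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Def]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\allowdisplaybreaks

\begin{document}

\title{Formation of solitary packets from small data for the 2D Zakharov-Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the quadratic Zakharov-Kuznetsov equation in the plane,
\[ \partial_t u+\partial_x\left(\Delta u+u^2\right)=0. \]
We show that nonzero localized solutions with nonnegative mean never decay, however small and smooth they are: a fixed amount of mass eventually stays in a ball of fixed size, which travels to the right at positive speed. For solutions that radiate away from the $x$-axis no sign condition is needed, and the integral of $u^+$ over the right half-plane is unbounded, whereas each soliton carries the same finite integral. The proof combines a monotonicity formula, valid for all solutions of finite energy, with a rigidity theorem based on a nonnegative solution of the linear equation.
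\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the Zakharov-Kuznetsov (ZK) equation
\begin{equation}\label{ZK}
\partial_t u+\partial_x\left(\Delta u+u^2\right)=0,\qquad u(0)=u_0,
\end{equation}
for a real function $u(t,z)$, $z=(x,y)\in\R^2$. It is a model for ion-sound waves in a magnetized plasma \cite{ZK,LLS}. Faminskii \cite{Fam} proved that it is globally well-posed in $H^k(\R^2)$ for every integer $k\geq1$, with continuous dependence on the data. The flow conserves the mass $\int u^2$ and the energy $\int e$, where $e=\frac12|\nabla u|^2-\frac13u^3$. It commutes with the scaling
\[ u_L(t,z)=L^2u(L^3t,Lz). \]
It has solitons $Q_c(x-ct,y)$, where $c>0$, $Q_c=cQ(\sqrt c\,\cdot)$, and $Q$ is the positive radial decaying solution of $\Delta Q-Q+Q^2=0$. They are orbitally and asymptotically stable \cite{dB,CMPS}.

\paragraph{Long-time behaviour of small solutions} As $c\to0$, $Q_c$ tends to $0$ in every $H^k$, but $\|Q_c\|_{L^1}$ and $\||z|Q_c\|_{L^2}$ stay constant. Data that are small in a weighted space are therefore far from all solitons, and one expects them to disperse. This is what happens for higher powers in dimension $2$. Scattering was proved by Farah, Linares and Pastor \cite{FLP} for quartic and higher nonlinearities. For the cubic one, it was proved by Anjolras \cite{Anj} for data small in
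\[ \mathcal X=\{u_0\in H^3(\R^2):\ |z|u_0\in L^2(\R^2)\}, \]
and by Correia and Kinoshita \cite{CK} in a critical space. For the quadratic equation in high dimension, see Herr and Kinoshita \cite{HK}.

For \eqref{ZK} itself, Mendez, Mu\~noz, Poblete and Pozo \cite{MMPP} proved local decay along a sequence of times, in growing regions that exclude $x\sim t$. Segata \cite{Seg} constructed solutions with prescribed free asymptotics. He also conjectured that small initial data give rise to scattering solutions. We show that small localized data can do the opposite: they can create a coherent structure which survives forever.

\begin{Def}
A solution $u$ \emph{forms a solitary packet} if there are $\beta,\eta>0$ such that, for every large $t$, some unit ball $B(t)\subset\{x>\beta t\}$ satisfies $\int_{B(t)}u(t)^2\geq\eta$.

It \emph{radiates} if $\displaystyle\liminf_{t\to\infty}\int_{|y|>\varepsilon t}u(t)^2>0$ for some $\varepsilon>0$.
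\end{Def}

We write $m=\|u_0\|_{L^2}^2$ and $h=m^2+\|\nabla u_0\|_{L^2}^2$. The main result is the following.

\begin{Theo}\label{main}
There is a universal constant $\kappa>0$ with the following property. Let $u_0\neq0$ satisfy $\langle z\rangle^2u_0\in H^1(\R^2)$, and let $u$ solve \eqref{ZK}. Assume that
\begin{equation}\label{mean}
\int_{\R^2}u_0>-\kappa\,\frac{m^2}{h},
\end{equation}
or that $u$ radiates. Then $u$ forms a solitary packet.

In particular, every nonzero Schwartz datum with $\int u_0\geq0$ forms a solitary packet.
\end{Theo}

The conclusion is stable under perturbations, and it is generic in the space where small solutions of the cubic equation scatter.

\begin{Cor}\label{generic}
The data that form a solitary packet contain an open and dense subset of $\mathcal X$.
\end{Cor}

Since $\int Q_c=\int Q$ for all $c$, the integral of $u$ over the right half-plane is a natural count of the solitons. For radiating solutions this count is infinite.

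\begin{Theo}\label{count}
Let $u_0\in H^1\cap L^1(\R^2)$. If $u$ radiates, then, with $u^+=\max(u,0)$,
\[ \limsup_{t\to\infty}\int_{x>0}u^+(t)=+\infty. \]
\end{Theo}

\begin{Rem}
\begin{itemize}
\item Theorem \ref{main} applies to $\varepsilon\varphi$ for every $\varepsilon>0$, as soon as $0\neq\varphi\in C_c^\infty$ and $\int\varphi\geq0$. For these data $\|u(t)\|_{L^p}$ does not tend to $0$ for any $p>2$. This rules out scattering, and also any modified scattering to a decaying wave. There is no conflict with \cite{Seg}, where the solutions are not claimed to be localized at $t=0$.
\item In dimension $1$, a nonzero localized datum with nonnegative mean generates a soliton of the Korteweg-de Vries equation, because the Lax operator has a weakly coupled bound state \cite{Sim}. Theorem \ref{main} gives an analogue without integrability.
\item Three points are left open. We do not prove that the packet converges to some $Q_c$. Theorem \ref{count} counts solitons only through their integral, and does not produce infinitely many separate packets. Finally, Theorem \ref{main} says nothing about solutions that violate \eqref{mean} and do not radiate.
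\end{itemize}
\end{Rem}

\paragraph{Outline of the article and major steps of the proof} Section \ref{s-kernel} constructs a nonnegative approximate solution of the linear equation. Section \ref{s-flux} proves a pointwise inequality for the energy flux. In section \ref{s-apriori} we state two propositions and deduce all the results from them. The propositions are proved in sections \ref{s-energy} and \ref{s-rigid}.

The mechanism is as follows. Set $\cL=\partial_x\Delta$. Formally, $U=\int_x^\infty u\,dx'$ satisfies
\[ (\partial_t+\cL)U=u^2\geq0. \]
Waves that leave the origin at finite speed deposit a wake $U\approx|z|^{-1}$, which is exactly the size dictated by the scaling. This wake emits new waves at every large scale, and those add to the wake. The situation resembles the critical case of Fujita's problem \cite{Fuj}, but the linear flow does not preserve positivity. It does, however, have one nonnegative solution with the right homogeneity, a product of two squared Airy functions. We use it as a test function, in the spirit of \cite{MP}, to show that $u$ cannot obey self-similar bounds (Proposition \ref{rigid}). Functionals that are linear in $u$ were used for ZK in \cite{MMPP}.

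It remains to turn this growth into a permanent structure. We prove that the energy located to the right of a fixed curve is almost nonincreasing, so that negative energy cannot be destroyed (Proposition \ref{mono}). Formulas of this type go back to Kato \cite{Kato} and to Martel and Merle \cite{MM}; see \cite{CMPS} for ZK. They are usually applied where the solution is small near the curve. Tao \cite{Tao} found a large-data monotonicity formula for the defocusing generalized Korteweg-de Vries equation. Ours holds for all $H^1$ solutions of \eqref{ZK}, with an error that is independent of the solution.

Throughout, $B_R$ is the ball of radius $R$ centred at $0$. We fix an even function $\chi\in C_c^\infty(-2,2)$, equal to $1$ on $[-1,1]$ and nonincreasing on $[0,\infty)$.

\section{Kernel estimate}\label{s-kernel}

As in \cite{GH,Anj}, we use the coordinates
\[ a=2^{-2/3}(x+\sqrt3\,y),\qquad b=2^{-2/3}(x-\sqrt3\,y), \]
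in which $\cL=\partial_a^3+\partial_b^3$ and $\partial_x=2^{-2/3}(\partial_a+\partial_b)$. We write $p\otimes q$ for the function $p(t,a)q(t,b)$.

Let $\Psi$ be the real solution of $\partial_t\Psi+\partial_a^3\Psi=0$ defined by
\[ \widehat\Psi(t,\xi)=|\xi|^{-1/2}e^{i\frac\pi4\operatorname{sgn}\xi}\,e^{it\xi^3}. \]
The classical formula (see \cite{VS})
\[ \operatorname{Ai}(s)^2=\frac1{2\pi^{3/2}}\int_0^\infty\xi^{-1/2}\cos\Big(\frac{\xi^3}{12}+s\xi+\frac\pi4\Big)\,d\xi \]
shows that, for $t>0$,
\begin{equation}\label{airy}
\Psi(t,a)=2\sqrt\pi\,(12t)^{-1/6}\operatorname{Ai}\big((12t)^{-1/3}a\big)^2\geq0.
\end{equation}
In particular $\Psi>0$ on an open subset of full measure of $\{t>0\}$.

For $j\geq0$, define $\Psi_j$ by $\widehat\Psi_j=(\chi(2^{-j}\xi)-\chi(2^{1-j}\xi))\widehat\Psi$. Then $\Psi_j(t,a)=2^{j/2}\Psi_0(8^jt,2^ja)$, and $\Psi-\sum_{j\geq0}\Psi_j$ is bounded. Fix an even Schwartz function $\zeta\geq0$ with $\int\zeta=1$ and $\operatorname{supp}\widehat\zeta\subset[-1,1]$. For an integer $n\geq1$, let $\Psi^n$ and $\Psi_j^n$ be the convolutions of $\Psi$ and $\Psi_j$ with $2^n\zeta(2^n\cdot)$. Then $\Psi^n\geq0$, and $\Psi_j^n=0$ for $j>n$.

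\begin{Lem}\label{kernel}
Let $\tau_j=2^{-j}+4^jt$. Uniformly in $n$, $j\geq0$ and $t\geq0$,
\[ |\Psi_j(t,a)|+|\Psi_j^n(t,a)|\lesssim\tau_j^{-1/2}(1+|a|/\tau_j)^{-8}. \]
\end{Lem}

\begin{proof}
After scaling, we have to bound $\int e^{i(a\xi+t\xi^3)}\omega(\xi)\,d\xi$, where $\omega$ is supported in $\frac12\leq|\xi|\leq2$ and has uniformly bounded derivatives. Van der Corput's lemma gives $O((1+t)^{-1/2})$. For $|a|\geq24(1+t)$, integration by parts gives $O(|a|^{-9})$.
\end{proof}

We now switch off each frequency when it leaves the unit interval. With a large constant $C_1$, set
\[ p_j=\chi(4^jt)\Psi_j^n\quad(0\leq j\leq n),\qquad p_{-1}=C_1\chi(t/2)\,\big(\zeta*\langle\cdot\rangle^{-8}\big)(a), \]
and
\[ p_{\leq j}=\sum_{l=-1}^jp_l,\qquad p=p_{\leq n},\qquad f_j=(\partial_t+\partial_a^3)p_j,\qquad I_j=[4^{-j},2\cdot4^{-j}]. \]
The spectrum of $p_j$ lies in $|\xi|\leq2^{j+1}$, and also in $|\xi|\geq2^{j-1}$ if $j\geq0$.

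\begin{Lem}\label{trunc}
One can choose $C_1$ so that the following holds for $t\geq0$, uniformly in $n$.
\begin{enumerate}
\item[(a)] $p\geq0$ everywhere, and $p\geq\Psi^n$ for $t\leq2$, $|a|\leq1$.
\item[(b)] $\|\langle a\rangle^2p_j\|_{L^2}\lesssim1$, $\ \|\langle a\rangle^2p_{\leq j}\|_{L^2}\lesssim\sqrt{j+2}$ \ and \ $\|\langle a\rangle^2f_j\|_{L^2}\lesssim4^j$.
\item[(c)] If $j\geq0$, then $f_j$ vanishes for $t\notin I_j$, and $p_j$ vanishes for $t\in I_l$ when $0\leq l<j$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $t\geq2$ we have $p=p_{-1}\geq0$. Let $t\leq2$. By Lemma \ref{kernel},
\[ \Big|\Psi^n-\sum_{j\geq0}p_j\Big|\lesssim1+\sum_{4^jt\geq1}\tau_j^{-1/2}\lesssim1, \]
and for $|a|\geq1$,
\[ \sum_{j\geq0}|p_j|\lesssim\sum_{4^jt\leq2}\tau_j^{15/2}|a|^{-8}\lesssim|a|^{-8}. \]
Since $\zeta*\langle\cdot\rangle^{-8}$ is comparable to $\langle a\rangle^{-8}$, this proves (a).

For $j\geq0$ we have $f_j=4^j\chi'(4^jt)\Psi_j^n$, which gives (c). Moreover $\tau_j\leq3$ on the support of $p_j$, so Lemma \ref{kernel} gives the first and third bounds of (b). The case $j=-1$ is clear. The second bound follows by almost orthogonality, because $(1+a^2)p_l$ has its spectrum in that of $p_l$.
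\end{proof}

\section{Positivity of the energy flux}\label{s-flux}

For a smooth function $u$ on $\R^2$, set
\[ P=\Delta u+u^2,\qquad D=\tfrac12P^2+u_{xx}P,\qquad \cH=|\nabla^2u|^2+|\nabla u|^{8/3}+u^4. \]
We will see that $D$ is the flux of energy towards the left. It has no sign, but it becomes positive after the addition of a divergence. This is an instance of systematic integration by parts, as in \cite{JM}. Here $u$ may change sign, so the usual multipliers containing $1/u$ must be modified.

\begin{Lem}\label{point}
There is a $C^1$ map $G:\R\times\R^2\to\R^2$, with $|G(u,q)|\lesssim u^2|q|+|q|^{7/3}$, such that every smooth $u$ satisfies
\begin{equation}\label{e-point}
2D-\tfrac43\det\nabla^2u-\operatorname{div}G(u,\nabla u)\geq10^{-3}u^4.
\end{equation}
\end{Lem}

\begin{proof}
All decimals below are exact. Put $Z=u_x^2+\frac15u_y^2$. We define functions $s\geq0$, $\psi$, $g_1$, $g_2$ of $(u,Z)$ as follows:
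\[
\begin{array}{lllll}
u\geq0: & Z=4.5\,s(u+s)^2, & \psi=2.1\,s(2u+3s), & g_1=\psi+0.69\,u^2, & g_2=\psi+0.155\,u^2,\\[2pt]
u=-v\leq0: & Z=4.5\,s^3, & \psi=2.1\,s(2v+3s), & g_1=\psi+5.5\,v^2, & g_2=\psi+2\,v^2.
\end{array}
\]
In both cases $\partial_u\psi=-4.2\,s$. The quantity $\lambda=Z\partial_Z\psi$ equals $4.2\,s(u+s)$ in the first case and $1.4\,s(v+3s)$ in the second. These expressions match at $u=0$, and $s\lesssim Z^{1/3}$. Hence $G=(g_1u_x,g_2u_y)$ is a $C^1$ function of $(u,\nabla u)$ and has the stated size.

Write $u_x^2=\theta Z$ and $u_y^2=5(1-\theta)Z$ with $\theta\in[0,1]$, and set
\[ V_1=4u^2-g_1-2\lambda\theta,\qquad V_2=2u^2-g_2-2\lambda(1-\theta). \]
We have
\[ 2D=3u_{xx}^2+4u_{xx}u_{yy}+u_{yy}^2+u^2(4u_{xx}+2u_{yy})+u^4. \]
Therefore the left side of \eqref{e-point} equals
\begin{multline*}
\big(3u_{xx}^2+\tfrac83u_{xx}u_{yy}+u_{yy}^2+V_1u_{xx}+V_2u_{yy}\big)+\big(\tfrac43u_{xy}^2-\tfrac{12}5\,\partial_Z\psi\,u_xu_yu_{xy}\big)\\
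+u^4-Z\big(\theta\,\partial_ug_1+5(1-\theta)\,\partial_ug_2\big).
\end{multline*}
(Where $Z=0$, we have $\lambda=0$, the term containing $\partial_Z\psi$ is absent, and $\theta$ is arbitrary.) Minimizing over the second derivatives, we find that this is at least $\Gamma(\theta)/44$, where
\[ \Gamma(\theta)=44u^4-44Z\big(\theta\,\partial_ug_1+5(1-\theta)\,\partial_ug_2\big)-11V_2^2-(3V_1-4V_2)^2-237.6\,\lambda^2\theta(1-\theta). \]
For fixed $(u,Z)$, this is a quadratic polynomial in $\theta$ with leading coefficient $(-44-196+237.6)\lambda^2\leq0$. It is therefore enough to consider $\theta=1$ and $\theta=0$. The ingredients are listed below, with $i=1$ for $\theta=1$ and $i=2$ for $\theta=0$.
\[
\begin{array}{c|c|c|c}
 & V_2 & 3V_1-4V_2 & -\partial_ug_i\\ \hline
u\geq0,\ \theta=1 & 1.845u^2-4.2us-6.3s^2 & 2.55u^2-21us-18.9s^2 & 4.2s-1.38u\\
u\geq0,\ \theta=0 & 1.845u^2-12.6us-14.7s^2 & 2.55u^2+37.8us+39.9s^2 & 4.2s-0.31u\\
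u\leq0,\ \theta=1 & -4.2vs-6.3s^2 & -4.5v^2-4.2vs-18.9s^2 & 4.2s+11v\\
u\leq0,\ \theta=0 & -7vs-14.7s^2 & -4.5v^2+15.4vs+39.9s^2 & 4.2s+4v
\end{array}
\]
For $u\geq0$ we obtain
\begin{align*}
\Gamma(1)&=0.053225\,u^4+4.338\,u^3s+2.187\,u^2s^2+14.04\,us^3+37.8\,s^4,\\
\Gamma(0)&=0.053225\,u^4+11.754\,u^3s+762.183\,u^2s^2+917.82\,us^3+189\,s^4,
\end{align*}
and all coefficients are positive. For $u=-v\leq0$ we obtain
\begin{align*}
\Gamma(1)&=23.75\,v^4-37.8\,v^3s-381.78\,v^2s^2+1437.12\,vs^3+37.8\,s^4\\
&\geq0.75\,v^4+v(v-3s)^2(23v+100s),\\
\Gamma(0)&=23.75\,v^4+vs\,(138.6\,v^2-417.06\,vs+467.28\,s^2)+189\,s^4.
\end{align*}
The quadratic form in the last line has negative discriminant. So $\Gamma\geq0.05\,u^4$ in all cases, which proves \eqref{e-point}.
\end{proof}

\begin{Lem}\label{coerc}
There are $c,C>0$ such that, for $u\in H^\infty(\R^2)$ and every smooth $w\geq0$ with $w$ and $\nabla w$ bounded,
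\[ \int wD\geq c\int w\cH-C\int|\nabla w|\,\cH^{7/8}. \]
\end{Lem}

\begin{proof}
Let $\mathcal E=\int|\nabla w|\cH^{7/8}$. We have $\det\nabla^2u=\partial_x(u_xu_{yy})-\partial_y(u_xu_{xy})$, and both $|\nabla u||\nabla^2u|$ and $|G|$ are $O(\cH^{7/8})$. Hence Lemma \ref{point} gives
\[ \int wD\geq c\int wu^4-C\mathcal E. \]
The quadratic form $3u_{xx}^2+\frac83u_{xx}u_{yy}+u_{yy}^2+\frac43u_{xy}^2$ is positive definite, so also
\[ \int wD\geq c\int w|\nabla^2u|^2-C\int wu^4-C\mathcal E. \]
A convex combination of these two inequalities controls $\int w(|\nabla^2u|^2+u^4)$. Finally,
\[ \int w|\nabla u|^{8/3}=-\int u\operatorname{div}\big(w|\nabla u|^{2/3}\nabla u\big)\lesssim\int w|u||\nabla u|^{2/3}|\nabla^2u|+\mathcal E, \]
and we conclude by Young's inequality with exponents $4,4,2$.
\end{proof}

\section{A priori estimate}\label{s-apriori}

\subsection{Statement of the main estimates}

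Fix $0\leq\vartheta\in C_c^\infty(-1,1)$ with $\int\vartheta^8=1$, and let $\Theta(s)=\int_{-\infty}^s\vartheta^8$. For $\epsilon\in(0,\frac12]$ and $X\in\R$, set
\[ r=(1+t+\epsilon^2y^2)^{1/4},\qquad \phi_X=\Theta\Big(\frac{x-X}{r}\Big),\qquad E_X[u](t)=\int e(u(t))\,\phi_X(t). \]
Since $\partial_X\phi_X=-\partial_x\phi_X$, we have for $X<X'$
\begin{equation}\label{layer}
\phi_X-\phi_{X'}=\int_X^{X'}\partial_x\phi_s\,ds\in[0,1].
\end{equation}

\begin{Prop}[monotonicity]\label{mono}
There are universal constants $\epsilon,c_0,C_0>0$ such that every $H^1$ solution of \eqref{ZK} satisfies, for all $X\in\R$ and $0\leq t_1\leq t_2$,
\[ E_X[u](t_2)+c_0\int_{t_1}^{t_2}\!\!\int\partial_x\phi_X\,u^4\leq E_X[u](t_1)+C_0(1+t_1)^{-1/2}. \]
\end{Prop}

The second statement is about self-similar objects on $\R_t\times\R^2_z$. A function $\bar u$ and a measure $\mu$ are called \emph{self-similar} if, for all $L>0$ and $g\in C_c(\R^3)$,
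\[ \bar u_L=\bar u,\qquad \int g(L^3t,Lz)\,d\mu=L^{-1}\int g\,d\mu. \]
Let $\Lambda=\{t=0,\ y=0\}$ be the $x$-axis at time $0$.

\begin{Prop}[rigidity]\label{rigid}
Let $\bar u\in L^2_{\rm loc}(\R^3)$ be real, and let $\mu$ be a Radon measure with $\mu\geq\bar u^2\,dt\,dz$ and $\mu(\Lambda)=0$. Assume that both are self-similar and supported in $\{t\geq0\}$, and that, for some $c_*\in\R$,
\begin{equation}\label{weak}
\iint\bar u\,(\partial_t+\cL)\varphi+\int\partial_x\varphi\,d\mu+c_*\varphi(0,0)=0\qquad\text{for all }\varphi\in C_c^\infty(\R^3).
\end{equation}
Then $c_*=0$, $\bar u=0$ and $\mu=0$.
\end{Prop}

\subsection{Preliminary estimates}

The conservation laws and the inequality $\|u\|_{L^3}^3\lesssim\|u\|_{L^2}^2\|\nabla u\|_{L^2}$ give $\|\nabla u(t)\|_{L^2}^2+\|u(t)\|_{L^3}^3\lesssim h$. We apply the local mass identity
\[ \frac d{dt}\int u^2\omega=\int u^2\cL\omega-\int\big(3u_x^2+u_y^2-\tfrac43u^3\big)\omega_x-2\int u_xu_y\omega_y \]
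to $\omega=1-\chi(|z|/R)$, and obtain
\begin{equation}\label{speed}
\int_{|z|\geq2R}u(t)^2\leq\int_{|z|\geq R}u_0^2+Ct\Big(\frac hR+\frac m{R^3}\Big).
\end{equation}

Let $\cS$ be the set of $u_0\in H^1$ such that
\[ E_X[u_L](t_1)<-C_0(1+t_1)^{-1/2}\qquad\text{for some }L\geq1,\ X\in\R,\ t_1\geq0. \]
By continuous dependence, $\cS$ is open in $H^1$.

\begin{Lem}[persistence]\label{persist}
If $u_0\in\cS$, then $u$ forms a solitary packet.
\end{Lem}

\begin{proof}
Let $v=u_L$. Constants may depend on $v$. By Proposition \ref{mono} there is $\eta>0$ such that $E_X[v](t)\leq-3\eta$ for $t\geq t_1$. The same proposition gives $\int_0^\infty\!\int\partial_x\phi_s\,v^4\leq C$, uniformly in $s$.

Let $T$ be large and $X'=X+\beta T$. By \eqref{layer}, $\int_0^\infty\!\int(\phi_X-\phi_{X'})v^4\leq C\beta T$. By the Cauchy-Schwarz inequality and conservation of mass, some $t\in[T/2,T]$ satisfies $\int(\phi_X-\phi_{X'})|v|^3\leq C\beta^{1/2}$. At that time,
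\[ E_{X'}[v]\leq E_X[v]+\frac13\int(\phi_X-\phi_{X'})|v|^3\leq-2\eta, \]
provided $\beta$ is small, independently of $T$. Proposition \ref{mono} then gives $E_{X'}[v](T)\leq-\eta$ for large $T$. In particular $\int\phi_{X'}|v(T)|^3\geq3\eta$.

The region $|y|\geq T^{3/2}$ contributes $o(1)$ to this integral, by \eqref{speed} and the boundedness of $v$ in $L^4$. Elsewhere $r\lesssim T^{3/4}$, so $\phi_{X'}(T)$ vanishes unless $x>\beta T/2$. Hence $\int_{x>\beta T/2}|v(T)|^3\geq2\eta$ for large $T$.

Tile this half-plane by unit squares $\Omega$ and sum the inequalities $\|v\|_{L^3(\Omega)}^3\lesssim\|v\|_{L^2(\Omega)}\|v\|_{H^1(\Omega)}^2$. We find a square with $\|v(T)\|_{L^2(\Omega)}\gtrsim\eta$. Scaling back to $u$ and covering by unit balls concludes the proof.
\end{proof}

The quantity to be controlled at large scales is
\[ F(L)=\int_0^1\!\!\int_{B_1}u_L^2=\frac1L\int_0^{L^3}\!\!\int_{B_L}u^2. \]
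Note that $F(L)\leq mL^2$ and $\int_0^{R^3}\!\int_{B_R}u_L^2=R\,F(RL)$. The next lemma says that it suffices to control $u$ on the right. Let $B_*$ be the open ball of centre $(10,0)$ and radius $5$.

\begin{Lem}\label{right}
Let $u_0\in H^1\cap L^1$. Then $\sup_{L\geq1}F(L)<\infty$ under either of the conditions
\[ \text{\rm(a)}\ \ \sup_{L\geq1}\int_0^2\!\!\int_{B_*}u_L^2<\infty,\qquad\qquad\text{\rm(b)}\ \ \limsup_{t\to\infty}\int_{x>0}u^+(t)<\infty. \]
\end{Lem}

\begin{proof}
Let $\gamma$ be smooth and nondecreasing, zero for $x\leq-2$, constant for $x\geq2$, and such that $\gamma'\geq1$ on $[-1,1]$. For $\varphi=\chi(t)\chi(y)\gamma(x)\chi(x/R)$, the equation gives
\begin{equation}\label{weakL}
\iint_{t>0}u_L^2\,\partial_x\varphi=-\iint_{t>0}u_L\,(\partial_t+\cL)\varphi-\int u_L(0)\varphi(0).
\end{equation}
The last term is bounded by $C\|u_0\|_{L^1}$.

In case (a), take $R=6$. Then $\partial_x\varphi\geq0$ outside $B_*$, so the left side is at least $F(L)-C$. The support of $\varphi$ lies in $\{t\leq2\}\times B_{16}$, so the Cauchy-Schwarz inequality gives
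\begin{equation}\label{iter}
F(L)+1\leq C\,(F(16L)+1)^{1/2}.
\end{equation}

In case (b), let $R\to\infty$ with $L$ fixed. The terms in which $\chi(x/R)$ is differentiated tend to $0$, by conservation of mass. Outside $B_{16}$, the only remaining term is the one containing $\partial_t\varphi$. Since $\partial_t\varphi\leq0$ is supported in $1\leq t\leq2$, this term is at most $C\sup_{t\geq L^3}\int_{x>0}u^+(t)$. So \eqref{iter} holds again, for large $L$.

Iterating \eqref{iter} $k$ times gives $F(L)+1\leq C^2(1+m\,16^{2k}L^2)^{2^{-k}}$. We let $k\to\infty$.
\end{proof}

Let $\ell_\pm$ be the length measure on the half-line $\Lambda\cap\{\pm x>0\}$. We extend $u$ by $0$ to negative times.

\begin{Lem}[limit at large scales]\label{limit}
There is a universal constant $\kappa>0$ with the following property. Let $0\neq u_0\in H^1\cap L^1$, and assume that $\sup_{L\geq1}F(L)<\infty$. Then $u$ does not radiate. Moreover, along a sequence $N\to\infty$, the measures
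\[ \rho_N=\frac1N\int_0^N(u_{e^\sigma})^2\,d\sigma \]
converge vaguely on $\R^3$ to $k_-\ell_-+k_+\ell_+$, where
\[ k_\pm\geq0,\qquad k_+-k_-=\int u_0,\qquad k_-+k_+\geq\kappa\,\frac{m^2}{h}. \]
\end{Lem}

\begin{proof}
The functions $u_L$, $L\geq1$, are bounded in $L^2_{\rm loc}(\R^3)$. Along a sequence, $\bar u_N=\frac1N\int_0^Nu_{e^\sigma}\,d\sigma$ converges weakly in $L^2_{\rm loc}$ to some $\bar u$, and $\rho_N$ converges vaguely to some $\rho$. A change of scale shifts $\sigma$, which modifies these averages by $O(1/N)$ locally. Hence $\bar u$ and $\rho$ are self-similar. Since $\rho_N\geq\bar u_N^2$, we have $\rho\geq\bar u^2$.

By self-similarity, the restriction of $\rho$ to $\Lambda$ has the form $k_-\ell_-+k_+\ell_+$. Let $\mu$ be the remaining part of $\rho$. Identity \eqref{weakL} holds for every $\varphi\in C_c^\infty(\R^3)$, and $\int u_L(0)\varphi(0)\to\varphi(0,0)\int u_0$. Averaging and passing to the limit gives \eqref{weak} with $c_*=\int u_0+k_--k_+$. By Proposition \ref{rigid}, $c_*=0$ and $\mu=0$.

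By \eqref{speed}, for large $L$ the mass in $B_L$ is at least $m/2$ up to time $cLm/h$. Therefore $\liminf F(L)\geq\kappa m^2/h$, and
\[ k_-+k_+=\rho([0,1]\times\overline{B_1})\geq\kappa m^2/h. \]

Finally, suppose that $u$ radiates. By \eqref{speed} there are $\varepsilon,\eta,K>0$ such that, for large $L$ and $t\in[L,2L]$, the mass in $\{|y|\geq\varepsilon L,\ |z|\leq KL\}$ is at least $\eta$. Then $\rho$ gives mass at least $\eta$ to the compact set $[0,1]\times\{|y|\geq\varepsilon,\ |z|\leq K\}$. This contradicts $\mu=0$.
\end{proof}

\subsection{Proof of the theorems}

Theorem \ref{count} follows at once from Lemma \ref{right}(b) and Lemma \ref{limit}.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{persist}, it suffices to show that $u_0\in\cS$. Suppose not. Then $E_X[u_L](t)\geq-C_0$ for all $L\geq1$, $X$ and $t$.

For $X\geq3$, the weight $\phi_X(0)$ vanishes on $B_1$. Since $\langle z\rangle^2u_0\in H^1\subset L^3$, we get
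\[ E_X[u_L](0)\leq L^4\int_{|z|\geq L}\big(|\nabla u_0|^2+|u_0|^3\big)\leq C. \]
Proposition \ref{mono}, applied to $u_L$, now gives $\int_0^\infty\!\int\partial_x\phi_X\,u_L^4\leq C$, uniformly in $L\geq1$ and $X\geq3$. On $[0,2]\times B_*$ we have $r\leq2$, hence $\phi_3-\phi_{17}=1$. By \eqref{layer}, $\int_0^2\!\int_{B_*}u_L^4\leq C$, and so
\begin{equation}\label{small}
\int_0^T\!\!\int_{B_*}u_L^2\leq C\,T^{1/2}\qquad(0<T\leq2,\ L\geq1).
\end{equation}
As $u_0\in L^1$, Lemmas \ref{right}(a) and \ref{limit} apply. In particular $u$ does not radiate. Passing to the limit in \eqref{small} on the open set $(-1,T)\times B_*$ gives $10k_+\leq CT^{1/2}$ for all small $T$. Thus $k_+=0$, and
\[ \int u_0=-k_-\leq-\kappa\,\frac{m^2}{h}. \]
Both alternatives in the hypothesis therefore fail, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
The set $\cS\cap\mathcal X$ is open in $\mathcal X$. By the previous proof, it contains every function in $C_c^\infty$ with positive integral. It remains to see that these functions are dense.

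Take $g\in C_c^\infty(\{1<|z|<2\})$ with $\int g=1$, and let $g_n=\frac1n\sum_{k=1}^n4^{-k}g(2^{-k}z)$. Then $\int g_n=1$ and $\|g_n\|_{\mathcal X}\lesssim n^{-1/2}$. Any $u_0\in C_c^\infty$ is thus the limit of $u_0+Kg_n$, whose integral is positive if $K$ is large. Since $C_c^\infty$ is dense in $\mathcal X$, this proves the claim.
\end{proof}

\section{Energy estimate}\label{s-energy}

We now prove Proposition \ref{mono}. By well-posedness and approximation of the data, we may assume that $u(t)\in H^\infty$. Write $\phi=\phi_X$ and $w=\partial_x\phi$.

Since $u_t=-P_x$, the energy density satisfies $\partial_te=\operatorname{div}(u_t\nabla u)+\frac12\partial_x(P^2)$. Integrating by parts, we find
\begin{equation}\label{dE}
\frac d{dt}\int e\phi=-\int wD-\int\phi_y\,Pu_{xy}-\int P\,\nabla u\cdot\nabla w+\int e\,\phi_t.
\end{equation}
We have $|r_y|\leq\epsilon/2$ and $r_t=\frac14r^{-3}$. With $\vartheta$ evaluated at $(x-X)/r$, this gives
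\[ w=r^{-1}\vartheta^8,\qquad|\phi_y|\leq\epsilon w,\qquad|\phi_t|\leq r^{-3}w,\qquad|\nabla w|\lesssim r^{-2}\vartheta^7=r^{-9/8}w^{7/8}. \]
Moreover $|Pu_{xy}|\lesssim\cH$, $|P||\nabla u|\lesssim\cH^{7/8}$ and $|e|\lesssim\cH^{3/4}$. By Lemma \ref{coerc}, the right side of \eqref{dE} is therefore at most
\[ -(c-C\epsilon)\int w\cH+C\int_{|x-X|\leq r}r^{-9/8}(w\cH)^{7/8}+C\int w\,r^{-3}\cH^{3/4}, \]
where $c$ and $C$ do not depend on $\epsilon$. Fix $\epsilon$ so that $C\epsilon\leq c/2$. Young's inequality gives
\[ \frac d{dt}\int e\phi+\frac c4\int w\cH\lesssim\int_{|x-X|\leq r}r^{-9}\,dz+\int w\,r^{-12}\,dz\lesssim\int_\R r^{-8}\,dy\lesssim(1+t)^{-3/2}. \]
Since $\cH\geq u^4$, integration in time concludes the proof. \qed

\section{Rigidity estimate}\label{s-rigid}

This section proves Proposition \ref{rigid}. By self-similarity, $\mu([0,4]\times B_R)\lesssim R$ for $R\geq1$. Hence $\langle z\rangle^{-4}\mu$ is a finite measure on $\{t\leq4\}$. The same argument works on any bounded time interval. By truncation, \eqref{weak} therefore extends to all $\varphi$ that are smooth on $\{t\geq0\}$, vanish for large $t$, and are $O(\langle z\rangle^{-4})$ together with all their derivatives.

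The hypothesis $\bar u\in L^2_{\rm loc}$, up to $t=0$, enters through the numbers
\begin{equation}\label{alpha}
\alpha_j=\|\langle z\rangle^{-2}\bar u\|_{L^2(I_j\times\R^2)},\qquad\text{which satisfy}\quad\sum_{j\geq0}\alpha_j^2<\infty.
\end{equation}

\subsection{Averages along the axis}

We would like to take $\partial_x\varphi=p\otimes p$, but $\partial_x$ cannot be inverted at frequencies where its symbol vanishes. For $\gamma>0$ we use instead the operators
\[ A_\gamma^\pm g(x,y)=\int_0^\infty e^{-\gamma s}g(x\mp s,y)\,ds,\qquad\text{which satisfy}\quad\partial_xA_\gamma^\pm g=\pm\big(g-\gamma A_\gamma^\pm g\big). \]
They commute with $\partial_t+\cL$. For $\delta\in(0,1]$ and $j\geq-1$, Minkowski's inequality gives
\begin{equation}\label{Abound}
\|\langle z\rangle^2A^\pm_{2^j\delta}\,g\|_{L^2}\leq C_\delta\,2^{-j}\|\langle z\rangle^2g\|_{L^2}.
\end{equation}
The error terms $\gamma A_\gamma^\pm g$ are handled by the next lemma.

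\begin{Lem}\label{average}
There is a function $\omega$ on $(0,1]$, with $\omega(\delta)\to0$ as $\delta\to0$, such that the following holds. If $j\geq-1$ and $|g|\leq\tau_j^{-1}(1+|z|/\tau_j)^{-8}$ on $\{t\geq0\}$, where $\tau_j=2^{-j}+4^jt$, then
\[ \int2^j\delta\,\big|A^\pm_{2^j\delta}\,g\big|\,d\mu\leq\omega(\delta). \]
\end{Lem}

\begin{proof}
By self-similarity we may take $j=0$. Let $d=1/\delta$. The convolution of two kernels of the form $\ell^{-1}(1+|x|/\ell)^{-4}$ is bounded by a constant times the one with the larger $\ell$. Hence
\[ \delta|A_\delta^\pm g|\lesssim K_\delta:=\frac1{d+t}\Big(1+\frac{|x|}{d+t}\Big)^{-4}\Big(1+\frac{|y|}{1+t}\Big)^{-4}. \]
Rescaling by the factor $d$, we get
\[ \int_{t\leq d}K_\delta\,d\mu\lesssim\int_{t\leq d^{-2}}\langle x\rangle^{-4}\Big(1+\frac{d|y|}{1+d^3t}\Big)^{-4}d\mu. \]
The integrand, extended by zero, is $O(\langle z\rangle^{-4})$ and tends to $0$ at every point outside $\Lambda$. Since $\mu(\Lambda)=0$, the integral tends to $0$.

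For $T=2^id$ with $i\geq0$, rescaling by the factor $T$ gives
\[ \int_{T<t\leq2T}K_\delta\,d\mu\lesssim\int_{T^{-2}<t\leq2T^{-2}}\langle z\rangle^{-4}\,d\mu. \]
The sum over $i$ is at most $\int_{0<t\leq2\delta^2}\langle z\rangle^{-4}d\mu$, which tends to $0$ as well.
\end{proof}

\subsection{The source at the origin}

We show that $c_*=0$. Fix $\delta$, and for $j\geq0$ consider the solution of the linear equation
\[ \varphi_j=\big(A^+_{2^j\delta}+A^-_{2^j\delta}\big)(\Psi_j\otimes\Psi_j). \]
We apply \eqref{weak} to $\chi(4^jt)\varphi_j$.

First, $(\partial_t+\cL)(\chi(4^jt)\varphi_j)=4^j\chi'(4^jt)\varphi_j$ is supported in $t\in I_j$. There, $\|\langle z\rangle^2\varphi_j\|_{L^2}\leq C_\delta2^{-j}$, by Lemma \ref{kernel} and \eqref{Abound}. Since $|I_j|^{1/2}=2^{-j}$, the first term of \eqref{weak} is at most $C_\delta\alpha_j$.

Next, $\partial_x\varphi_j=2^j\delta\,(A^-_{2^j\delta}-A^+_{2^j\delta})(\Psi_j\otimes\Psi_j)$. By Lemmas \ref{kernel} and \ref{average}, the second term of \eqref{weak} is at most $C\omega(\delta)$.

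Finally, $\varphi_j(0,0)$ does not depend on $j$, by scaling. Letting $j\to\infty$, we obtain
\[ |c_*|\int_\R e^{-\delta|s|}\,\Psi_0(0,2^{-2/3}s)^2\,ds\leq C\omega(\delta). \]
As $\delta\to0$ the integral has a positive limit. Therefore $c_*=0$.

\subsection{Proof of the rigidity estimate}

Let $p$ be as in Lemma \ref{trunc}, with $n$ large. We decompose
\[ p\otimes p=\sum_{j=-1}^n\big(\Phi_j'+\Phi_j''\big),\qquad \Phi_j'=\sum_{\substack{\max(k,l)=j\\|k-l|\leq2}}p_k\otimes p_l,\qquad\Phi_j''=p_j\otimes p_{\leq j-3}+p_{\leq j-3}\otimes p_j. \]
On the spectrum of $\Phi_j''$ we have $|\xi_a+\xi_b|\geq2^{j-2}$ and $|\xi_a|,|\xi_b|\leq2^{j+1}$. There, $\partial_x^{-1}$ is $2^{-j}$ times the convolution with a fixed Schwartz function, rescaled to length $2^{-j}$ with constant $L^1$ norm. In particular it obeys the bound \eqref{Abound}. We apply \eqref{weak} to
\[ \varphi=\sum_{j=-1}^n\big(A^+_{2^j\delta}\Phi_j'+\partial_x^{-1}\Phi_j''\big). \]
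Since $c_*=0$, this gives
\begin{equation}\label{final}
\int p\otimes p\,d\mu=\sum_{j=-1}^n\int2^j\delta\,A^+_{2^j\delta}\Phi_j'\,d\mu-\iint\bar u\,(\partial_t+\cL)\varphi.
\end{equation}

\paragraph{The averaged terms} By Lemma \ref{kernel} and the definition of $p_{-1}$, we have $|\Phi_j'|\lesssim\tau_j^{-1}(1+|z|/\tau_j)^{-8}$. By Lemma \ref{average}, the sum in \eqref{final} is at most $Cn\,\omega(\delta)$, where $C$ does not depend on $n$ or $\delta$.

\paragraph{The truncation error} Let $j\geq0$. By Lemma \ref{trunc}(c), $p_j\otimes f_l=0$ for $0\leq l<j$. So $(\partial_t+\cL)\Phi_j'$ and $(\partial_t+\cL)\Phi_j''$ contain only two kinds of terms, which we estimate by Lemma \ref{trunc}(b) and the inequality $\langle z\rangle\lesssim\langle a\rangle\langle b\rangle$.
\begin{itemize}
\item The terms with a factor $f_j$ are supported in $t\in I_j$. Their norm in $L^2(\langle z\rangle^4dz)$ is $O(4^j\sqrt{j+2})$.
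\item The terms $p_j\otimes f_{-1}$ and $f_{-1}\otimes p_j$ are supported in $t\leq2$. Their norm in that space is $O(1)$.
\end{itemize}
The operators $A^+_{2^j\delta}$ and $\partial_x^{-1}$ gain a factor $C_\delta2^{-j}$, and $|I_j|^{1/2}=2^{-j}$. The index $j=-1$ contributes $O_\delta(1)$. The Cauchy-Schwarz inequality therefore gives
\[ \Big|\iint\bar u\,(\partial_t+\cL)\varphi\Big|\leq C_\delta\Big(1+\sum_{j=0}^n\sqrt{j+2}\,\alpha_j\Big). \]
For any fixed $j_0$, the part of this sum with $j>j_0$ is at most $(n+2)(\sum_{j>j_0}\alpha_j^2)^{1/2}$. By \eqref{alpha}, the truncation error is thus $o(n)$ as $n\to\infty$, for each fixed $\delta$.

\paragraph{The main term} Suppose that $\bar u\neq0$. By \eqref{airy}, there is a compact set $K\subset\{t_0\leq t<8t_0\}$, for some $t_0>0$, on which $\Psi\otimes\Psi>0$ and $\iint_K\bar u^2>0$. The sets
\[ K_j=\{(8^{-j}t,2^{-j}z):\ (t,z)\in K\} \]
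are pairwise disjoint, and $\iint_{K_j}\bar u^2=2^{-j}\iint_K\bar u^2$.

We have $\Psi^n(t,a)=2^{j/2}\Psi^{n-j}(8^jt,2^ja)$, and $\Psi^k\to\Psi$ locally uniformly on $\{t>0\}$ as $k\to\infty$. So there are $j_1$ and $c>0$ such that, for $j_1\leq j\leq n-j_1$, the set $K_j$ lies in $\{t\leq2,\ |a|\leq1,\ |b|\leq1\}$ and $\Psi^n\otimes\Psi^n\geq c\,2^j$ on it. By Lemma \ref{trunc}(a) and the inequality $\mu\geq\bar u^2$,
\[ \int p\otimes p\,d\mu\geq c\,(n-2j_1)\iint_K\bar u^2. \]
We divide \eqref{final} by $n$ and let $n\to\infty$. This gives $c\iint_K\bar u^2\leq C\omega(\delta)$ for every $\delta$, which is absurd. Hence $\bar u=0$.

\paragraph{Conclusion} Equation \eqref{weak} now reads $\partial_x\mu=0$. So $\mu=dx\otimes\nu$ for a Radon measure $\nu$ in the variables $(t,y)$. By self-similarity, $\nu(\{|t|\leq R^3,\ |y|\leq R\})$ does not depend on $R>0$, so $\nu$ is concentrated at the origin. Then $\mu$ is carried by $\Lambda$, and therefore $\mu=0$. This completes the proof of Proposition \ref{rigid}. \qed

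\begin{thebibliography}{99}
\bibitem{Anj} P. Anjolras, Scattering of the 2D modified Zakharov-Kuznetsov equation, arXiv preprint (2025).

\bibitem{dB} A. de Bouard, Stability and instability of some nonlinear dispersive solitary waves in higher dimension, {\it Proc. Roy. Soc. Edinburgh Sect. A}, 126 (1996), pp.~89--112.

\bibitem{CK} S. Correia and S. Kinoshita, Global well-posedness and scattering for the 2D modified Zakharov-Kuznetsov equation, {\it arXiv:2507.23397}.

\bibitem{CMPS} R. C\^ote, C. Mu\~noz, D. Pilod and G. Simpson, Asymptotic stability of high-dimensional Zakharov-Kuznetsov solitons, {\it Arch. Ration. Mech. Anal.}, 220 (2016), pp.~639--710.

\bibitem{Fam} A. V. Faminskii, The Cauchy problem for the Zakharov-Kuznetsov equation, {\it Differ. Equations}, 31 (1995), pp.~1002--1012.

\bibitem{FLP} L. G. Farah, F. Linares and A. Pastor, A note on the 2D generalized Zakharov-Kuznetsov equation: local, global, and scattering results, {\it J. Differ. Equations}, 253 (2012), pp.~2558--2571.

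\bibitem{Fuj} H. Fujita, On the blowing up of solutions of the Cauchy problem for $u_t=\Delta u+u^{1+\alpha}$, {\it J. Fac. Sci. Univ. Tokyo Sect. I}, 13 (1966), pp.~109--124.

\bibitem{GH} A. Gr\"unrock and S. Herr, The Fourier restriction norm method for the Zakharov-Kuznetsov equation, {\it Discrete Contin. Dyn. Syst.}, 34 (2014), pp.~2061--2068.

\bibitem{HK} S. Herr and S. Kinoshita, The Zakharov-Kuznetsov equation in high dimensions: small initial data of critical regularity, {\it J. Evol. Equ.}, 21 (2021).

\bibitem{JM} A. J\"ungel and D. Matthes, An algorithmic construction of entropies in higher-order nonlinear PDEs, {\it Nonlinearity}, 19 (2006), pp.~633--659.

\bibitem{Kato} T. Kato, On the Cauchy problem for the (generalized) Korteweg-de Vries equation, {\it Adv. Math. Suppl. Stud.}, 8 (1983), pp.~93--128.

\bibitem{LLS} D. Lannes, F. Linares and J.-C. Saut, The Cauchy problem for the Euler-Poisson system and derivation of the Zakharov-Kuznetsov equation, {\it Progr. Nonlinear Differential Equations Appl.}, 84 (2013), pp.~181--213.

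\bibitem{MM} Y. Martel and F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, {\it Arch. Ration. Mech. Anal.}, 157 (2001), pp.~219--254.

\bibitem{MMPP} A. J. Mendez, C. Mu\~noz, F. Poblete and J. C. Pozo, On local energy decay for large solutions of the Zakharov-Kuznetsov equation, {\it Comm. Partial Differential Equations}, 46 (2021), pp.~1440--1487.

\bibitem{MP} E. Mitidieri and S. I. Pohozaev, A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities, {\it Proc. Steklov Inst. Math.}, 234 (2001).

\bibitem{Seg} J. Segata, Existence of wave operators for Zakharov-Kuznetsov equation in two space dimensions, {\it arXiv:2507.01288}.

\bibitem{Sim} B. Simon, The bound state of weakly coupled Schr\"odinger operators in one and two dimensions, {\it Ann. Physics}, 97 (1976), pp.~279--288.

\bibitem{Tao} T. Tao, Two remarks on the generalised Korteweg-de Vries equation, {\it Discrete Contin. Dyn. Syst.}, 18 (2007), pp.~1--14.

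\bibitem{VS} O. Vall\'ee and M. Soares, {\it Airy functions and applications to physics}, Imperial College Press (2004).

\bibitem{ZK} V. E. Zakharov and E. A. Kuznetsov, Three-dimensional solitons, {\it Sov. Phys. JETP}, 39 (1974), pp.~285--286.
\end{thebibliography}

\end{document}
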